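\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Hs}{{\mathcal H}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Thullen type extension and complete K\"ahler domains]{Thullen type extension across pluripolar sets and the structure of complete K\"ahler domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Chen, Wu and Wang on the extension of plurisubharmonic functions across closed pluripolar sets, together with a version that allows poles, and we show that it fails for closed polar sets. We also show that every complete K\"ahler domain in $\C^n$ is a pseudoconvex domain with a closed pluripolar set removed. This yields the Ohsawa-Takegoshi theorem on such domains, conjectured by Ohsawa, with the optimal constant.
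\end{abstract}

\maketitle

\section{Introduction}

A Thullen type theorem says that an analytic object which extends across a small part of a thin set extends across all of it. For plurisubharmonic (psh) functions and complex hypersurfaces this is due to Siu \cite{Siu}. Harvey-Polking \cite{HP} showed that it is enough to extend the function along a nonpluripolar family of transversal discs, and Chen-Wu-Wang replaced the hypersurface by a complete pluripolar set. To state their result, write points of $\C^{n+1}$, $n\ge1$, as $(z,w)\in\C^n\times\C$, and put $E_z=\{w:(z,w)\in E\}$, $\varphi_z=\varphi(z,\cdot)$, $\D_r=\{|w|<r\}$ and $\D=\D_1$.

\begin{theorem}[cf. \cite{CWW}]\label{th:CWW}
Let $E\subset\D^n\times\D_r$, $r<1$, be closed and complete pluripolar in $\D^{n+1}$, and let $\varphi\in PSH(\D^{n+1}\setminus E)$. If $\varphi_z$ is bounded above near $E_z$ for all $z$ in a set $A$ of positive Lebesgue measure, then $\varphi$ has a psh extension to $\D^{n+1}$.
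\end{theorem}

They conjectured \cite[\S4]{CWW} that this holds for every closed pluripolar $E\subset\D^n\times\D_r$ and every nonpluripolar $A$. We prove a stronger statement. Call a closed subset $E$ of a complex manifold of dimension $n+1$ \emph{almost pluripolar} if $E\setminus Z$ is pluripolar for some closed set $Z\subset E$ with $\Hs^{2n-1}(Z)=0$. Here $\Hs^s$ is Hausdorff measure.

\begin{theorem}\label{th:main}
Let $D\subset\C^n$ be a domain, let $E\subset D\times\D_r$, $r<1$, be closed and almost pluripolar in $D\times\D$, and let $\varphi\in PSH((D\times\D)\setminus E)$. Let $A\subset D$ be a nonpluripolar set such that $E_z$ is polar for $z\in A$.
\begin{enumerate}
\item[(a)] If $\varphi_z$ is bounded above near $E_z$ for every $z\in A$, then $\varphi$ has a psh extension to $D\times\D$.
\item[(b)] If $\varphi_z$ has a superharmonic majorant on a neighborhood of $E_z$ for every $z\in A$, then $\varphi=u-v$ outside $E$, where $u,v\in PSH(D\times\D)$ and $v$ is pluriharmonic outside $E$.
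\end{enumerate}
If $E$ is pluripolar, the assumption that $E_z$ is polar can be omitted.
\end{theorem}

Part (a) contains the conjecture. Part (b) is a psh analogue of E.~E.~Levi's theorem on meromorphic continuation. The condition $E\subset D\times\D_r$ disappears if (a) is put in local form:

\begin{corollary}\label{cor:slice}
Let $E$ be a closed pluripolar subset of an open set $U\subset\C^{n+1}$, and let $\varphi\in PSH(U\setminus E)$. There is a pluripolar set $P\subset\C^n$ such that for all $(z,w)\in U$ with $z\notin P$, the function $\varphi$ has a psh extension near $(z,w)$ if and only if $\varphi_z$ is bounded above near $w$.
\end{corollary}

The condition on $A$ is necessary, as one sees from $\max\{\rho(z)-\log|w|,0\}$ with $\rho$ psh and $\rho|_A=-\infty$. The exponent $2n-1$ is also optimal. In Proposition \ref{pr:example} we show that (a) fails for a compact set $E$ with $\Hs^{2n}(E)<\infty$ which is a complex hypersurface outside a compact set of Hausdorff dimension $2n-1$. In particular, ``pluripolar'' cannot be replaced by ``polar''.

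The closest earlier results are the following. Ben Messaoud-El Mir \cite{BE} extended closed positive currents across \emph{complete} pluripolar sets under a mass condition on a nonpluripolar family of slices. Xieping Wang \cite{Wang1,Wang2} proved that compact complete pluripolar sets are removable for psh functions in dimension at least two. Very recently, Chen-Yang \cite[Theorem 1.3]{CY} proved that if $E$ is closed and pluripolar in a bounded pseudoconvex domain $U$, then psh functions on $U\setminus E$ extend to its envelope of holomorphy. In view of Chirka \cite{Chirka}, this is the pluripolar case of our first step, Proposition \ref{pr:concave}. Our second step, which handles the slices and the poles, applies Yamaguchi's theorem on the capacity of fibres to the superlevel sets of $\varphi$. For holomorphic functions with polar singularities, compare Sadullaev-Chirka \cite{SC}.

Theorem \ref{th:CWW} was derived in \cite{CWW} from an $L^2$ extension theorem for a single point of a bounded complete K\"ahler domain. That result, generalized in \cite{Wang2}, is a special case of a conjecture of Ohsawa \cite{Ohsawa95} (see \cite{Wang2}): the Ohsawa-Takegoshi theorem \cite{OT} should hold on all bounded complete K\"ahler domains. We go in the opposite direction and obtain $L^2$ extension from the removal of singularities.

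\begin{theorem}\label{th:structure}
Let $\Omega$ be a domain in a complex manifold $M$, and suppose that $\Omega$ carries a complete K\"ahler metric $\omega$. Then there is a locally pseudoconvex domain $\widehat\Omega\subset M$ containing $\Omega$ with the following properties.
\begin{enumerate}
\item[(a)] The set $\widehat\Omega\setminus\Omega$ is pluripolar. Moreover, $Y\setminus\Omega$ is pluripolar in $Y$ for every connected complex submanifold $Y\subset\widehat\Omega$ which meets $\Omega$.
\item[(b)] All psh functions and all holomorphic functions on $\Omega$ extend to $\widehat\Omega$, and $\omega$ extends as a closed positive current.
\end{enumerate}
\end{theorem}

If $M$ is Stein, then $\widehat\Omega$ is Stein by \cite{DG}, so it is the envelope of holomorphy of $\Omega$. Complete K\"ahler domains in $\C^n$ were known to be pseudoconvex when the boundary is real analytic (Grauert \cite{Grauert}) or $C^1$ (Ohsawa \cite{Ohsawa80}), and more generally when $\Omega$ is the interior of its closure (Diederich-Pflug \cite{DP}). Theorem \ref{th:structure} makes no assumption on the boundary, and it settles Ohsawa's conjecture:

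\begin{theorem}\label{th:OT}
Let $\Omega\subset\C^n\times\D$ be a complete K\"ahler domain, $\Omega'=\Omega\cap\{w=0\}$, and $\varphi\in PSH(\Omega)$. Every $f\in{\mathcal O}(\Omega')$ with $\int_{\Omega'}|f|^2e^{-\varphi}<\infty$ has an extension $F\in{\mathcal O}(\Omega)$ such that
$$
\int_\Omega|F|^2e^{-\varphi}\le\pi\int_{\Omega'}|f|^2e^{-\varphi}.
$$
\end{theorem}

The constant is attained on the polydisc. For pseudoconvex $\Omega$ this is the theorem of B\l ocki \cite{Blocki} (see also Guan-Zhou \cite{GZ}), to which we reduce the general case.

\section{Pseudoconcave sets and singularities of psh functions}

We normalize $d^c$ so that $dd^c\log|w|=\delta_0$. Functions in $PSH$ are not identically $-\infty$ on any component, and pluripolar means locally pluripolar. By Josefson's theorem \cite{Josefson}, a pluripolar set $E\subset\C^{n+1}$ lies in $\{\rho=-\infty\}$ for some $\rho\in PSH(\C^{n+1})$. The set $\{z:\rho_z\equiv-\infty\}$ is pluripolar, since it lies in $\{\rho(\cdot,w_0)=-\infty\}$ for every $w_0$. Hence $E_z$ is polar for all $z$ outside a pluripolar set. This accounts for the last sentence of Theorem \ref{th:main}. We shall also use that planar polar sets have zero length.

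An open set $G$ in a complex manifold $M$ is \emph{locally pseudoconvex} if every point of $M$ has a coordinate neighborhood whose intersection with $G$ is pseudoconvex or empty. The complement of such a set is called \emph{pseudoconcave}. For $0<\delta,r<1$, consider the Hartogs figure
$$
H=H_{\delta,r}=(\D_\delta^n\times\D)\cup\bigl(\D^n\times(\D\setminus\ov\D_r)\bigr).
$$
We need two classical results.

\begin{theorem}[cf. \cite{DG}]\label{th:hartogs}
An open subset $G$ of a manifold of dimension $n+1$ is locally pseudoconvex if and only if, in every chart containing $\ov\D^{n+1}$ and for every Hartogs figure $H$, the inclusion $\ov H\subset G$ implies $\D^{n+1}\subset G$.
\end{theorem}

\begin{theorem}[cf. \cite{Yamaguchi}, \cite{Slodkowski}]\label{th:yamaguchi}
Let $G\subset\C^k$ be a domain, and let $K\subset G\times\D$ be pseudoconcave in $G\times\C$. Then $x\mapsto\log\capa K_x$ is psh or identically $-\infty$ on $G$, where $\capa$ is logarithmic capacity.
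\end{theorem}

Since this function is upper semicontinuous, the case $k>1$ follows from the case $k=1$ by restriction to lines.

Now let $E\subset M$ be closed and almost pluripolar, $\dim M=n+1$, and let $\varphi\in PSH(M\setminus E)$. The \emph{singular set} $S(\varphi)\subset E$ is the closed set of points near which $\varphi$ is not bounded above. The function $\varphi$ has a unique psh extension to $M\setminus S(\varphi)$, again denoted by $\varphi$. Indeed, outside $Z$ this is the classical extension theorem for psh functions which are locally bounded above, and closed sets of zero $\Hs^{2n}$-measure are removable for all psh functions by Shiffman \cite{Shiffman}.

For pluripolar $E$ the next result follows from \cite{CY} and \cite{Chirka}. We give a direct proof which also covers the exceptional set $Z$.

\begin{proposition}\label{pr:concave}
The set $S=S(\varphi)$ is pseudoconcave.
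\end{proposition}

\begin{proof}
Take a chart as in Theorem \ref{th:hartogs} with $S\cap\ov H=\emptyset$, and put $c=\max_{\ov H}\varphi$. It is enough to prove $\varphi\le c$ almost everywhere on $\D^{n+1}$. The mean value inequality then gives $\varphi\le c$ on $\D^{n+1}\setminus S$, so that $S\cap\D^{n+1}=\emptyset$.

Choose $\rho\in PSH(\C^{n+1})$ with $\rho\le0$ on $\ov\D^{n+1}$ and $\rho=-\infty$ on $(E\setminus Z)\cap\ov\D^{n+1}$. Let $Z'\subset\C^n$ be the projection of $Z\cap\ov\D^{n+1}$. It is compact and $\Hs^{2n-1}(Z')=0$, so the radial projection of $Z'\setminus\{0\}$ is a null subset of the unit sphere. Therefore almost every $(a,b)\in\D^{n+1}\setminus\ov H$ satisfies
$$
\rho(a,b)>-\infty,\qquad ta\notin Z'\ \text{ for all }t>0.
$$
Fix such a point. With $\|\cdot\|$ the maximum norm, put
$$
R=\{\lambda\in\C:\delta\le\|\lambda a\|\le1\},\qquad K_0=\{\lambda\in R:\lambda a\in Z'\text{ or }\|\lambda a\|=1\}.
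$$
The segment $[0,1]$ misses the compact set $K_0$. By Runge's theorem there is $g\in{\mathcal O}(\C^*)$ with $g(1)=1$ and $\log|g|\le-2$ on $K_0$. Let
$$
Q=R\times\ov\D,\qquad K=(K_0\times\ov\D)\cup\{(\lambda,w)\in Q:(\lambda a,w)\in S\}.
$$
For small $\varepsilon>0$, the psh function $\log|g(\lambda)|+\varepsilon\rho(\lambda a,w)$ on $\C^*\times\C$ exceeds $-1$ at $(1,b)$. It is at most $-2$ on $K_0\times\ov\D$ and equals $-\infty$ on the rest of the compact set $K$. Psh and holomorphic hulls agree in a pseudoconvex domain \cite[Theorem 4.3.4]{Hormander}, so there is $f\in{\mathcal O}(\C^*\times\C)$ with $f(1,b)=1$ and $|f|<1$ on $K$.

The curve $V=\{f=1\}$ misses $K$. Thus $\varphi(\lambda a,w)$ is defined near $V\cap Q$, and $(\lambda a,w)\in\ov H$ for $(\lambda,w)\in V\cap\partial Q$. The maximum principle on $V$ gives $\varphi(a,b)\le c$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}

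We first measure the singularities of a subharmonic function by the capacity of its superlevel sets. See \cite{Ransford} for the potential theory used here. For a finite positive measure $\nu$ on $\ov\D$, put $p_\nu(w)=\int\log|w-\zeta|\,d\nu(\zeta)$.

Let $F\subset\D$ be a compact polar set and $\phi$ a subharmonic function on $\D\setminus F$. We say that $\phi$ has \emph{finite order} if it has a superharmonic majorant $h$ on a neighborhood of $F$. Then $\phi-h$ extends subharmonically across $F$, so $\phi\in L^1_{\rm loc}(\D)$ and $dd^c\phi$ is a signed measure. Its negative part $\mu$ is carried by $F$, and we call it the \emph{pole measure} of $\phi$. The function $\phi+p_\mu$ extends subharmonically across $F$. Conversely, if $\phi+p_\nu$ is bounded above near $F$, then $\phi$ has finite order and $\mu\le\nu$. We also allow $\phi\equiv-\infty$, with $\mu=0$.

\begin{lemma}\label{le:capacity}
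Suppose $F\subset\D_s$, $s<1$, and $\phi<0$ on $\partial\D_s$. Let $a$ be a positive Lipschitz function on $\ov\D$. For $t>0$ put
$$
K_t=F\cup\{w\in\ov\D_s\setminus F:\phi(w)\ge ta(w)\},\qquad V(t)=-\log\capa K_t\in(0,\infty].
$$
As $t\to\infty$, the quotient $t/V(t)$ tends to $\int a^{-1}d\mu$ if $\phi$ has finite order, and to $\infty$ otherwise.
\end{lemma}

\begin{proof}
The sets $K_t$ are compact in $\D_s$ and decrease to $F$, so $V(t)\to\infty$. If some $K_t$ is polar, then $\phi$ is bounded above near $F$, $\mu=0$, and the assertion is clear. Otherwise let $\nu_t$ be the equilibrium measure of $K_t$. It does not charge $F$. By Frostman's theorem $p_{\nu_t}\ge-V(t)$ everywhere, with equality on $K_t$ outside a polar set. Since $(a(\zeta)-a(w))\log|w-\zeta|$ is bounded, every $\nu$ satisfies
\begin{equation}\label{eq:commute}
ap_\nu-C\nu(\ov\D)\le p_{a\nu}\le ap_\nu+C\nu(\ov\D)\quad\text{on }\ov\D.
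\end{equation}
Below, $C$ denotes constants independent of $t$.

Suppose $\phi$ has finite order, and let $\nu=a^{-1}\mu$. On $\ov\D_s\setminus F$ we have $\phi+p_\mu\le C$, so \eqref{eq:commute} gives $p_\nu\le C-t$ on $K_t\setminus F$. Hence
$$
-V(t)\,\nu(F)\le\int p_{\nu_t}\,d\nu=\int p_\nu\,d\nu_t\le C-t,
$$
and $\limsup t/V(t)\le\int a^{-1}d\mu$.

Conversely, suppose $L=\liminf t/V(t)<\infty$. The function $\phi+\frac{t}{V(t)}p_{a\nu_t}$ is subharmonic and bounded above on $\D_s\setminus K_t$. Its upper limit is at most $Ct/V(t)$ on $\partial\D_s$. At a boundary point $\zeta\in K_t$ with $p_{\nu_t}(\zeta)=-V(t)$, its upper limit is at most
$$
ta(\zeta)+\frac t{V(t)}\bigl(C-a(\zeta)V(t)\bigr)=\frac{Ct}{V(t)}.
$$
By the extended maximum principle it is at most $Ct/V(t)$ on $\D_s\setminus K_t$. Choose $t_j\to\infty$ such that $t_j/V(t_j)\to L$ and $\nu_{t_j}$ converges weakly to a probability measure $\nu$ on $F$. In the limit, $\phi+Lp_{a\nu}\le CL$ on $\D_s\setminus F$. Thus $\phi$ has finite order and $\mu\le La\nu$, which gives $\int a^{-1}d\mu\le L$.
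\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Extend $\varphi$ to the complement of $S=S(\varphi)$. By Proposition \ref{pr:concave}, $S$ is pseudoconcave in $D\times\C$. Its fibres over $A$ are polar, so \emph{all} its fibres are polar by Theorem \ref{th:yamaguchi}. If $\varphi_z$ has finite order, let $\mu_z$ be its pole measure on $S_z$ and $m(z)$ the mass of $\mu_z$. Otherwise put $m(z)=\infty$. For $z\in A$ the assumed majorization persists on the polar set $E_z\setminus S_z$, by the mean value inequality. So $m<\infty$ on $A$, and $m=0$ on $A$ in case (a).

Fix $s\in(r,1)$ and a domain $G\subset\subset D$. Subtracting a constant, which does not affect $\mu_z$, we may assume $\varphi<0$ on $\ov G\times\partial\D_s$. Let $a$ be pluriharmonic and positive near $\ov G\times\ov\D$. For $t>0$ put
$$
K^{a,t}=\{(z,w)\in G\times\ov\D_s:(z,w)\in S\text{ or }\varphi(z,w)\ge ta(z,w)\}.
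$$
This set is closed in $G\times\C$ and misses $G\times\partial\D_s$. Near each of its points, its complement is a sublevel set of the psh function $\varphi-ta$ on a pseudoconvex open set. So $K^{a,t}$ is pseudoconcave, and
$$
U_a(z,t)=\log\capa K^{a,t}_z<0
$$
is psh or identically $-\infty$ in $z$. The same argument, applied to $\varphi-\re\tau$, shows that $U_1(z,\re\tau)$ is psh or identically $-\infty$ on $G\times\{\re\tau>0\}$.

\medskip
\emph{Step 1. The function $m$ is constant outside a pluripolar set.}
For $b>0$, Kiselman's minimum principle \cite{Kiselman} says that
$$
W_b(z)=\inf_{t>0}\bigl(U_1(z,t)+t/b\bigr)
$$
is psh or identically $-\infty$ on $G$. By Lemma \ref{le:capacity} and the monotonicity of $U_1$ in $t$,
$$
m(z)<b\ \Longrightarrow\ W_b(z)=-\infty\ \Longrightarrow\ m(z)\le b.
$$
Letting $G$ exhaust $D$, we see that $m\le b$ on $D$ whenever $\{m<b\}$ is nonpluripolar. Hence $m=m_0:=\sup_Dm$ outside a pluripolar set. In particular $m=m_0$ at some point of $A$, so $m_0<\infty$.

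If $m_0=0$, as happens in case (a), then every $\varphi_z$ extends across $S_z$. The maximum principle gives $\varphi\le0$ on $(G\times\D_s)\setminus S$. As $G$ is arbitrary, $S=\emptyset$. This proves (a), and for (b) we may assume $m_0>0$.

\medskip
\emph{Step 2. The moments of $\mu_z$ are holomorphic.}
By Lemma \ref{le:capacity},
$$
\lim_{t\to\infty}\frac{U_a(z,t)}t=-\Bigl(\int\frac{d\mu_z(w)}{a(z,w)}\Bigr)^{-1}=:\Phi_a(z),
$$
and the limit is finite almost everywhere. By the compactness theorem for negative psh functions, the convergence holds in $L^1_{\rm loc}(G)$. Thus $dd^c\Phi_a\ge0$. Take $a=1+\varepsilon g$, where $g$ is the real part of a holomorphic polynomial in $(z,w)$. Uniformly on $G\cap\{m=m_0\}$ we have
$$
\Phi_a(z)=-\frac1{m_0}-\frac\varepsilon{m_0^2}\int g(z,w)\,d\mu_z(w)+O(\varepsilon^2).
$$
Letting $\varepsilon\to0$ through both signs, we find that $\int g\,d\mu_z$ is pluriharmonic as a distribution in $z$. Consequently $c_k(z)=\int w^kd\mu_z(w)$ and $z_jc_k(z)$ are annihilated by $\partial\bar\partial$, and
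$$
\frac{\partial c_k}{\partial\bar z_j}=\frac{\partial^2(z_jc_k)}{\partial z_j\partial\bar z_j}-z_j\frac{\partial^2c_k}{\partial z_j\partial\bar z_j}=0.
$$
So there is a set $D_0\subset D$ of full measure on which every $c_k$, $k\ge0$, agrees with a holomorphic function on $D$.

\medskip
\emph{Step 3. Construction of $v$.}
Let $(z_0,w_0)\in(D\times\D)\setminus S$. Some ray from $w_0$ misses the polar set $S_{z_0}$. Hence $\log(w-\zeta)$ has a holomorphic branch near the polynomially convex set $\{w_0\}\times S_{z_0}$. By the Oka-Weil theorem, $\log|w-\zeta|$ is a uniform limit of real parts of polynomials in $(w,\zeta)$ on a neighborhood of this set. That neighborhood contains $\{w\}\times S_z$ for $(z,w)$ near $(z_0,w_0)$.

Integrate against $\mu_z$ and use Step 2. We obtain pluriharmonic functions near $(z_0,w_0)$ which converge to $p_{\mu_z}(w)$ uniformly on the dense subset where $z\in D_0$. They therefore converge uniformly near $(z_0,w_0)$. It follows that there is a pluriharmonic function $v$ on $(D\times\D)\setminus S$ with $v_z=p_{\mu_z}$ for $z\in D_0$. Since $v\le m_0\log2$, it extends to a psh function on $D\times\D$. Finally, $\varphi_z+v_z$ is bounded above near $S_z$ for $z\in D_0$. By part (a), $u=\varphi+v$ extends to a psh function on $D\times\D$.
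\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:slice}]
Consider the countably many products $B\times\Delta\subset\subset U$ of a ball and a disc, with rational centers and radii, such that $E\cap(\ov B\times\partial\Delta)=\emptyset$. If such a product meets $S(\varphi)$, then the set of $z\in B$ for which $\varphi_z$ is bounded above on $\Delta\setminus E_z$ is pluripolar, by Theorem \ref{th:main}. Let $P$ be the union of these sets and of $\{z:E_z\text{ is not polar}\}$.

Suppose $z\notin P$ and $\varphi_z$ is bounded above near $w$. Since $E_z$ is relatively closed and has zero length, $(z,w)$ lies in one of our products with $\varphi_z$ bounded above on $\Delta\setminus E_z$. This product misses $S(\varphi)$. The converse is obvious.
\end{proof}

\section{Proof of Theorem \ref{th:structure}}

We may assume $\dim M=n+1\ge2$, since in dimension one we can take $\widehat\Omega=\Omega$. The plan is to extend the metric first. The following lemma turns such an extension into pluripolarity. It is essentially contained in Vigny's work \cite{Vigny} on the capacity of the Dinh-Sibony Sobolev space, and we include a proof.

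\begin{lemma}\label{le:pluripolar}
Let $Y$ be a connected complex manifold, $F\ne Y$ a closed subset, and $T$ a closed positive $(1,1)$-current on $Y$. Suppose there are smooth functions $f_j:Y\to[0,1]$ converging pointwise to $\one_F$ such that $df_j\wedge d^cf_j\le\varepsilon_jT$ with $\varepsilon_j\to0$. Then $F$ is pluripolar.
\end{lemma}

\begin{proof}
Since $df_j\to0$ in $L^2_{\rm loc}$, the function $\one_F$ is constant almost everywhere. So $F$ has measure zero.

Let $B\subset\C^k$ be a coordinate ball, $\beta=dd^c|x|^2$, and $u\in PSH(B)$ with $|u|\le1$. Put $R_l=(dd^cu)^l\wedge\beta^{k-1-l}$ for $0\le l<k$. We claim that for real $\theta\in C_0^\infty(B)$,
\begin{equation}\label{eq:CLN}
\Bigl|\int\theta f_j\,dd^cu\wedge R_l\Bigr|^2\le C\varepsilon_j+C\int f_j^2\,d\theta\wedge d^c\theta\wedge R_l,
\end{equation}
with $C$ independent of $u$ and $j$. For smooth $u$, integration by parts and the Schwarz inequality bound the left side by
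$$
\int_{\supp\theta}du\wedge d^cu\wedge R_l\ \cdot\ 2\int(\varepsilon_j\theta^2T+f_j^2\,d\theta\wedge d^c\theta)\wedge R_l,
$$
and the Chern-Levine-Nirenberg inequalities give \eqref{eq:CLN}. The general case follows by regularization and the monotone convergence theorem of Bedford-Taylor \cite{BT}.

Let $j\to\infty$ in \eqref{eq:CLN}. If $\beta\wedge R_l$ does not charge $F$, then neither does $dd^cu\wedge R_l$. By induction on $l$, $(dd^cu)^k$ does not charge $F$. Thus compact subsets of $F\cap B$ have zero Bedford-Taylor capacity, and $F$ is pluripolar by \cite{BT}.
\end{proof}

As $\omega$ is complete, $\Omega$ has a smooth exhaustion function $\psi\ge0$ with $d\psi\wedge d^c\psi\le\omega$. Let $\one_\Omega\omega$ be the extension of $\omega$ by zero. Consider the largest open subset of $M$ on which this form has locally integrable coefficients and is closed as a current. Let $\widetilde\Omega$ be the component of this set containing $\Omega$.

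\begin{lemma}\label{le:tilde}
If a connected complex submanifold $Y\subset\widetilde\Omega$ meets $\Omega$, then $Y\setminus\Omega$ is pluripolar in $Y$. In particular, $\widetilde\Omega\setminus\Omega$ is pluripolar.
\end{lemma}

\begin{proof}
The local psh potentials of $\one_\Omega\omega$ are smooth on $\Omega$. Since $Y$ is connected, they are not identically $-\infty$ on any open subset of $Y$. Their restrictions define a closed positive current $T$ on $Y$ which equals $\omega|_Y$ on $Y\cap\Omega$. Let $\kappa:{\mathbb R}\to[0,1]$ be smooth, with $\kappa=1$ on $(-\infty,1]$ and $\kappa=0$ on $[2,\infty)$. Apply Lemma \ref{le:pluripolar} to $f_j=1-\kappa(\psi/j)$, extended by $1$ outside $\Omega$.
\end{proof}

The main point is that $\widetilde\Omega$ is locally pseudoconvex. We begin in dimension two. The argument adapts the known fact that harmonic functions of finite energy on complete K\"ahler manifolds are pluriharmonic (see Gromov \cite{Gromov} and Napier-Ramachandran \cite{NR}). Our harmonic function is not known in advance to have finite energy, and the identity $\sigma\wedge\sigma=0$ below makes up for this. Put $\omega_{FS}=\frac12dd^c\log(1+|w|^2)$.

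\begin{lemma}\label{le:surface}
Let $\Delta\subset\C$ be a disc, $X\subset\Delta\times\PP^1$ an open set containing $\Delta\times\{\infty\}$, and $\alpha$ a K\"ahler form on $X$. Suppose that
\begin{enumerate}
\item[(i)] there is a smooth function $\psi\ge0$ on $X$ with $d\psi\wedge d^c\psi\le\alpha$ which tends to $\infty$ at every boundary point of $X$ in $\Delta\times\PP^1$;
\item[(ii)] there are a disc $\Delta_1\subset\Delta$ and $m<\infty$ such that, for almost every $z\in\Delta_1$, the set $\PP^1\setminus X_z$ is polar and $\int_{X_z}\alpha\le m$.
\end{enumerate}
Then $X$ has full measure, and $\one_X\alpha$ is locally integrable and closed on $\Delta\times\PP^1$.
\end{lemma}

\begin{proof}
We may assume $\Delta=\D$ and $\ov\D_\delta\subset\Delta_1$. We may replace $X$ by its component containing $\D\times\{\infty\}$. This preserves (i) and (ii), and if that component has full measure then it is the only one. We may also add to $\alpha$ the sum $\alpha_0$ of the Poincar\'e form of $\D$ and $\omega_{FS}$. Then $\alpha\ge\alpha_0$, and $\alpha$ is complete by (i). Norms will refer to $\alpha$, and we put
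$$
\En(f)=\int_Xdf\wedge d^cf\wedge\alpha.
$$

Let $g(z)$ be a smooth positive superharmonic function on $\D$ which equals $-\log|z|$ for $|z|\ge\delta$. Regard $g$ as a function on $X$ and put $\sigma=-dd^cg$. Then $0\le\sigma\le C\alpha$ and $\sigma\wedge\sigma=0$. By (ii),
$$
\|\sigma\|_{L^2}^2\le C\int_X\sigma\wedge\alpha<\infty.
$$
Exhaust $X$ by smoothly bounded domains $X_j\subset\subset X_{j+1}$ and solve the Dirichlet problems
$$
dd^cG_j\wedge\alpha=-\sigma\wedge\alpha\ \text{ in }X_j,\qquad G_j=0\ \text{ on }\partial X_j.
$$
Extend $G_j$ by zero. The maximum principle gives $0\le G_j\le G_{j+1}\le g$. By Green's formula,
$$
\En(G_j)=\int G_j\,\sigma\wedge\alpha,\qquad\En(G_k-G_j)=\int(G_k-G_j)\,\sigma\wedge\alpha\quad(k\ge j).
$$
Hence $G=\lim G_j$ satisfies $\En(G)<\infty$ and $\En(G-G_j)\to0$. By Harnack's theorem $h=g-G$ is harmonic with respect to $\alpha$, and $0\le h\le g$.

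We claim that $h=0$. The real $(1,1)$-form $\gamma=-dd^ch=\sigma+dd^cG$ satisfies $\gamma\wedge\alpha=0$, so it is anti-self-dual. Therefore
$$
-|\gamma|^2dV=\gamma\wedge\gamma=(\gamma-\sigma)\wedge(\gamma+\sigma)=dd^cG\wedge(\gamma+\sigma).
$$
By completeness there are $\kappa_\varepsilon\in C_0^\infty(X)$ with $0\le\kappa_\varepsilon\le1$, $|d\kappa_\varepsilon|\le\varepsilon$, and $\kappa_\varepsilon\to1$ as $\varepsilon\to0$. Stokes' theorem yields
\begin{align*}
\|\kappa_\varepsilon\gamma\|_{L^2}^2&=2\int\kappa_\varepsilon\,d\kappa_\varepsilon\wedge d^cG\wedge(\gamma+\sigma)\\
&\le C\varepsilon\,\En(G)^{1/2}\bigl(\|\kappa_\varepsilon\gamma\|_{L^2}+\|\sigma\|_{L^2}\bigr).
\end{align*}
Letting $\varepsilon\to0$ gives $\gamma=0$, so $h$ is pluriharmonic. For almost every $z\in\Delta_1$, the function $h_z$ is bounded and harmonic outside a polar subset of $\PP^1$, hence constant. By the identity theorem $h(z,w)=h(z,\infty)$ on $X$. Since $h(\cdot,\infty)$ is harmonic on $\D$ and lies between $0$ and $g$, it vanishes. This proves the claim.

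Thus $\En(g)<\infty$ and $\En(g-G_j)\to0$. The first fact for $|z|\ge\delta$, and (ii) for $|z|\le\delta$, give
\begin{equation}\label{eq:vertical}
\int_Xdd^c|z|^2\wedge\alpha<\infty.
\end{equation}
The functions $\chi_j=G_j/g$ are Lipschitz, have compact support in $X$, and increase to $1$ on $X$. Since $g\,d\chi_j=d(G_j-g)+(1-\chi_j)dg$, we get
\begin{equation}\label{eq:parabolic}
\int_{X\cap\{|z|<t\}}d\chi_j\wedge d^c\chi_j\wedge\alpha\longrightarrow0\qquad(t<1).
\end{equation}
As $\alpha\ge\alpha_0$, it follows that $d\chi_j\to0$ in $L^2_{\rm loc}(\D\times\PP^1,\alpha_0)$. So $\one_X=\lim\chi_j$ is constant almost everywhere, and $X$ has full measure.

Next let $\theta=\theta_1(z)\theta_2(w)$, with real $\theta_1\in C_0^\infty(\D)$ and $\theta_2\in C_0^\infty(\C)$. Take $\theta_2=1$ on so large a disc that $\theta_1d\theta_2$ has compact support in $X$. By \eqref{eq:vertical} and \eqref{eq:parabolic}, the functions $\eta_j=\theta\chi_j$ have bounded energy. Moreover,
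$$
I_j:=\int\eta_j^2\,dd^c|w|^2\wedge\alpha=-2\int\eta_j\,d\eta_j\wedge d^c|w|^2\wedge\alpha\le C\En(\eta_j)^{1/2}I_j^{1/2},
$$
so $I_j$ is bounded. Together with \eqref{eq:vertical}, this shows that the trace of $\one_X\alpha$, and hence every coefficient, is locally integrable. Finally, for a test $1$-form $\tau$ on $\D\times\PP^1$,
$$
\Bigl|\int\chi_j\,d\tau\wedge\alpha\Bigr|^2=\Bigl|\int d\chi_j\wedge\tau\wedge\alpha\Bigr|^2\le C\int_{X\cap\supp\tau}d\chi_j\wedge d^c\chi_j\wedge\alpha\int_{X\cap\supp\tau}\alpha_0\wedge\alpha.
$$
The right side tends to $0$, so $\one_X\alpha$ is closed.
\end{proof}

\begin{proposition}\label{pr:metric}
Let $B\times\D$ be a coordinate chart of $M$, where $B\subset\C^n$ is a ball. Suppose $B\times(\D\setminus\ov\D_r)\subset\Omega$ for some $r\in(0,1)$, and $B_1\times\D\subset\widetilde\Omega$ for some ball $B_1\subset B$. Then $B\times\D\subset\widetilde\Omega$.
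\end{proposition}

\begin{proof}
We first compactify the fibres. The set $B\times(\D\setminus\ov\D_r)$ is Stein and has trivial second cohomology, so $\omega=dd^c\phi$ there with $\phi$ smooth. It suffices to treat each smaller ball concentric with $B$ which meets $B_1$. Call this ball $B$ again, and shrink $B_1$ to lie in it. Choose $r<r_1<r_2<1$ and a smooth function $\theta(w)\ge0$ which equals $1$ for $|w|\le r_1$ and $0$ for $|w|\ge r_2$. Put $\beta=dd^c|z|^2+\omega_{FS}$ and
$$
X=\bigl(\Omega\cap(B\times\D)\bigr)\cup\bigl(B\times(\PP^1\setminus\ov\D_r)\bigr),\qquad
\alpha=\begin{cases}\omega+C_0\beta,&|w|<r_1,\\ dd^c(\theta\phi)+C_0\beta,&|w|>r.\end{cases}
$$
For large $C_0$, the form $\alpha$ is K\"ahler on $X$ and dominates $d(\theta\psi)\wedge d^c(\theta\psi)$. The function $\theta\psi$ tends to $\infty$ at the boundary of $X$ in $B\times\PP^1$. It is enough to show that $X$ has full measure and that $\one_X\alpha$ is locally integrable and closed on $B\times\C$.

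Over $B_1$ this is already true, and the complement of $X$ is pluripolar there by Lemma \ref{le:tilde}. The direct image of $\one_X\alpha$ on $B_1$ is a closed current of degree zero, hence a constant $m$. Thus for almost every $z\in B_1$, the set $\PP^1\setminus X_z$ is polar and $\int_{X_z}\alpha=m$.

Given $z_0\in B$, choose a ball $B_0\subset B$ about $z_0$ and a nonempty open set $\Xi\subset\C^n\setminus\{0\}$ with $B_0+\Xi\subset B_1$. Fix $\xi\in\Xi$. By Fubini's theorem, Lemma \ref{le:surface} applies over $\Delta=L\cap B$ for almost every complex line $L$ parallel to $\xi$ and meeting $B_0$. For these lines the restriction $T_L$ of the form $\one_X\alpha$ to $\Delta\times\PP^1$ is a closed positive current. Its fibre integral is again constant almost everywhere, so it equals $m$. Hence $X$ has full measure over $B_0$, and $\int_{X_z}\alpha=m$ for almost every $z\in B_0$. Since $\alpha=C_0\beta$ near $w=\infty$, the function
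$$
p(z,w)=\int_{\zeta\in X_z}\log|w-\zeta|\ \alpha
$$
belongs to $L^1_{\rm loc}(B_0\times\C)$. Put $v=p+C_0|z|^2$.

We claim that $dd^c(v|_{\Delta\times\C})=T_L$ for the lines above. The current $T_L-m\omega_{FS}$ is exact on $\Delta\times\PP^1$, and $H^1(\Delta\times\PP^1,{\mathcal O})=0$. So it equals $dd^cf$ for a quasi-psh function $f$, which is smooth near $w=\infty$. Then $v_1=f+\frac m2\log(1+|w|^2)$ is a potential of $T_L$ on $\Delta\times\C$. For almost every $z\in\Delta$, the functions $v_1(z,\cdot)$ and $p(z,\cdot)$ have the same Laplacian, and their difference tends to $f(z,\infty)$ at infinity. Hence $v_1=p+f(\cdot,\infty)$ almost everywhere. Restricting the equation for $f$ to $w=\infty$ gives $dd^cf(\cdot,\infty)=C_0dd^c|z|^2$ on $\Delta$, and the claim follows.

Now integrate the claim over the lines $L$ against nonnegative test functions. For every vector $\eta\in\Xi\times\C$, we find that the nonnegative function $\one_X\alpha(\eta,i\eta)$ is locally integrable on $B_0\times\C$ and equals the distribution $dd^cv(\eta,i\eta)$. The coefficients of a Hermitian form are fixed linear combinations of its values at finitely many vectors of the open set $\Xi\times\C$. So $\one_X\alpha$ is locally integrable and equals $dd^cv$ on $B_0\times\C$. In particular it is closed.
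\end{proof}

\begin{proof}[Proof of Theorem \ref{th:structure}]
We verify the criterion of Theorem \ref{th:hartogs} for $\widetilde\Omega$. Suppose $H=H_{\delta,r}\subset\widetilde\Omega$ in some chart, and let $(z_0,w_0)\in\D^{n+1}$. By Lemma \ref{le:tilde} there is $\rho\in PSH(\C^{n+1})$ with $\rho=-\infty$ on $H\setminus\Omega$. On almost every complex line through $(z_0,w_0)$ we have $\rho\not\equiv-\infty$. Apply a shear $(z,w)\mapsto(z+(w-w_0)\xi,w)$ with $\xi$ small, decrease $\delta$, and shrink and rescale the base $\D^n$ slightly. In this way we may assume $\rho_{z_0}\not\equiv-\infty$.

Let $G$ be the open set of $z\in\D^n$ such that $\{z\}\times\partial\D_s\subset\Omega$ for some $s\in(r,1)$. It contains every $z$ with $\rho_z\not\equiv-\infty$. So its complement is pluripolar, and $G$ is connected, contains $z_0$ and meets $\D_\delta^n$. The set
$$
G'=\{z\in G:\{z\}\times\ov\D_r\subset\widetilde\Omega\}
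$$
is open and nonempty. It is also closed in $G$, by Proposition \ref{pr:metric} applied to $B\times\D_s$, where $B$ is a small ball about a limit point and $s$ is the radius belonging to that point. Hence $G'=G$ and $(z_0,w_0)\in\widetilde\Omega$.

Thus $\widetilde\Omega$ is locally pseudoconvex, and $\widetilde\Omega\setminus\Omega$ is a closed pluripolar subset of it. Each $\varphi\in PSH(\Omega)$ has a singular set $S(\varphi)\subset\widetilde\Omega$. Define $\widehat\Omega$ as the interior of
$$
\bigcap_{\varphi\in PSH(\Omega)}\bigl(\widetilde\Omega\setminus S(\varphi)\bigr).
$$
It contains $\Omega$ as a dense subset, so it is connected. By Proposition \ref{pr:concave} and Theorem \ref{th:hartogs} it is locally pseudoconvex in $M$. Lemma \ref{le:tilde} gives (a). Psh functions and the form $\omega$ extend by construction. If $f\in{\mathcal O}(\Omega)$, then $|f|$ is psh, hence locally bounded on $\widehat\Omega$, and so $f$ extends across the closed pluripolar set $\widehat\Omega\setminus\Omega$.
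\end{proof}

\section{Proof of Theorem \ref{th:OT}}

Apply Theorem \ref{th:structure} with $M=\C^n\times\D$. We obtain a pseudoconvex domain $\widehat\Omega\subset\C^n\times\D$ to which $\varphi$ extends. Let $Y$ be a component of $\widehat\Omega'=\widehat\Omega\cap\{w=0\}$.

If $Y$ meets $\Omega$, then $Y\setminus\Omega$ is closed and pluripolar in $Y$. Since $\varphi$ is locally bounded above on $\widehat\Omega$, we have $f\in L^2_{\rm loc}(Y)$. Closed pluripolar sets are removable for locally square integrable holomorphic functions, by a theorem of Siciak (see \cite[\S2]{CWW}). So $f$ extends holomorphically to $Y$. If $Y$ does not meet $\Omega$, put $f=0$ on $Y$.

This defines $\hat f\in{\mathcal O}(\widehat\Omega')$ with the same weighted norm as $f$. The pseudoconvex case of the theorem \cite{Blocki} provides an extension $F\in{\mathcal O}(\widehat\Omega)$ of $\hat f$ with
$$
\int_{\widehat\Omega}|F|^2e^{-\varphi}\le\pi\int_{\widehat\Omega'}|\hat f|^2e^{-\varphi}=\pi\int_{\Omega'}|f|^2e^{-\varphi}.
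$$
Its restriction to $\Omega$ is the required function. \qed

\section{Polar sets for which the conclusion of Theorem \ref{th:main} fails}

Chen-Yang \cite[Proposition 3.11]{CY} showed that their extension theorem fails for some closed sets of Lebesgue measure zero. The sets below have finite $\Hs^{2n}$-measure, so they are polar in $\C^{n+1}$. Recall that closed sets of zero $\Hs^{2n}$-measure are removable \cite{Shiffman}. For a related phenomenon, see J\"oricke's Cantor sets of dimension one whose polynomial hulls have interior points \cite{Joricke}.

\begin{proposition}\label{pr:example}
For every $n\ge1$ there are compact sets $Z\subset E\subset\D_{1/2}^{n+1}$ and a continuous function $\varphi\in PSH(\C^{n+1}\setminus E)$ such that
\begin{enumerate}
\item[(a)] $\Hs^{2n}(E)<\infty$, $Z$ has Hausdorff dimension $2n-1$, and $E\setminus Z$ is a nonempty complex hypersurface in $\C^{n+1}\setminus Z$;
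\item[(b)] $\varphi=0$ outside $\D_{1/2}^{n+1}$, and $\varphi$ tends to $+\infty$ at every point of $E\setminus Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
We take $\log^+(1/|P|)$ on a ball, with $P$ a polynomial, and hide its jump along the boundary sphere under functions of the same kind on much smaller balls. Write $N=n+1$ and, for $j\ge1$,
$$
r_j=2^{-j^2},\qquad R_j=2\sqrt N\,r_j,\qquad k_j=Nj\bigl((j+1)^2+1\bigr)+3.
$$
Constants $C$ will depend only on $n$.

We construct a tree. A node $\alpha$ of generation $j$ has a center $a=a_\alpha\in\C^N$, an open ball $B_\alpha=B(a,R_j)$, and a polynomial
$$
P_\alpha(x)=P_{\alpha'}(x)\prod_{i=1}^N\frac12\Bigl(\Bigl(\frac{x_i-a_i}{r_j}\Bigr)^{k_j}-1\Bigr),
$$
where $\alpha'$ is the parent of $\alpha$. The first generation is a single node with center $0$, for which $P_{\alpha'}$ means $1$. The centers of the children of $\alpha$ form a maximal $r_{j+1}$-separated subset of
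$$
\Gamma_\alpha=\partial B_\alpha\cap\{|P_\alpha|\le1\}.
$$
As $\beta$ runs through these children, we have
\begin{equation}\label{eq:cover}
\Gamma_\alpha\subset\bigcup_\beta B(a_\beta,r_{j+1}),\qquad|P_\beta|\le|P_\alpha|\ \text{ on }B(a_\beta,r_{j+1}).
\end{equation}

Let us count the children. The set $V_\alpha=\{P_\alpha=0\}$ consists of at most $Cj^4$ hyperplanes $\{x_i=c\}$. The identity
$$
\frac1{\zeta^k-1}=\frac1k\sum_{\lambda^k=1}\frac\lambda{\zeta-\lambda}
$$
shows that $|\zeta^k-1|$ is at least the distance from $\zeta$ to the $k$-th roots of unity. Put $\delta=r_{j+1}$, and let $x\in\partial B_\alpha$ have distance at least $\delta$ from $V_\alpha$. Then each of the $Nj$ factors in the definition of $P_\alpha(x)$ has modulus at least $\delta/2$. One of them has modulus at least $2^{k_j-2}$, because $|x_i-a_i|\ge2r_j$ for some $i$. Hence
$$
|P_\alpha(x)|\ge2^{k_j-2}(\delta/2)^{Nj}=2.
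$$
So $\Gamma_\alpha$ lies within distance $\delta$ of $V_\alpha$. The disjoint balls $B(a_\beta,\delta/2)$ therefore lie in a union of at most $Cj^4$ sets of the form
$$
\{x:|x_i-c|\le2\delta,\ R_j-\delta\le|x-a|\le R_j+\delta\}.
$$
For fixed $x_i$, the section of such a set has volume at most $C\delta R_j^{2n-1}$. So the set has volume at most $C\delta^3R_j^{2n-1}$, and $\alpha$ has at most $Cj^4(r_j/r_{j+1})^{2n-1}$ children. The number $M_j$ of nodes of generation $j$ thus satisfies
\begin{equation}\label{eq:count}
M_j\le C^j(j!)^4\,r_j^{1-2n}=r_j^{1-2n-o(1)}.
\end{equation}

Let $Z$ be the set of points every neighborhood of which meets infinitely many $B_\alpha$, and put
$$
E=Z\cup\bigcup_\alpha\bigl(V_\alpha\cap\ov B_\alpha\bigr).
$$
The balls of all descendants of a node $\alpha$ of generation $j$ lie in $B(a_\alpha,2R_j)$. Hence $Z$ and $E$ are compact, and for each $j$ the set $Z$ is covered by $M_j$ closed balls of radius $2R_j$. By \eqref{eq:count}, $Z$ has dimension at most $2n-1$, and
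$$
\Hs^{2n}(E)\le C\sum_jM_j\,j^4r_j^{2n}<\infty.
$$
Since $E$ contains an open piece of a hyperplane, $E\ne Z$.

For $x\notin E$ define
$$
\varphi(x)=\max\bigl(\{0\}\cup\{-\log|P_\alpha(x)|:x\in B_\alpha\}\bigr).
$$
Let $x_0\notin Z$ and $I=\{\alpha:x_0\in B_\alpha\}$. A small neighborhood of $x_0$ meets only the finitely many balls with $x_0\in\ov B_\alpha$. If $x_0\in\partial B_\alpha$, then either $|P_\alpha|>1$ near $x_0$, or by \eqref{eq:cover} there is a child $\beta\in I$ with $|P_\beta|\le|P_\alpha|$ near $x_0$. So near $x_0$ we have
$$
E=\bigcup_{\alpha\in I}V_\alpha,\qquad\varphi=\max\bigl(\{0\}\cup\{-\log|P_\alpha|:\alpha\in I\}\bigr).
$$
Thus $E\setminus Z$ is a hypersurface, $\varphi$ is continuous and psh outside $E$, and $\varphi\to+\infty$ at $E\setminus Z$. After a dilation, $E$ and the support of $\varphi$ lie in $\D_{1/2}^{n+1}$.

Finally, $E_z$ is empty for $z\in\D^n\setminus\ov\D_{1/2}^n$, while $\varphi$ has no psh extension to $\D^{n+1}$. Theorem \ref{th:main} therefore forces $\Hs^{2n-1}(Z)>0$, so the dimension of $Z$ is exactly $2n-1$.
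\end{proof}

Theorem \ref{th:main} and Proposition \ref{pr:example} determine the critical dimension of $Z$, but they leave the following endpoint undecided.

\begin{question}
Does Theorem \ref{th:main} remain true if one only assumes $\Hs^{2n-1}(Z)<\infty$?
\end{question}

\begin{thebibliography}{99}

\bibitem{BT} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

\bibitem{BE} H. Ben Messaoud and H. El Mir, \emph{Tranchage et prolongement des courants positifs ferm\'es}, Math. Ann. \textbf{307} (1997), 473--487.

\bibitem{Blocki} Z. B\l ocki, \emph{Suita conjecture and the Ohsawa-Takegoshi extension theorem}, Invent. Math. \textbf{193} (2013), 149--158.

\bibitem{CWW} B.-Y. Chen, J. Wu and Xu Wang, \emph{Ohsawa-Takegoshi type theorem and extension of plurisubharmonic functions}, Math. Ann. \textbf{362} (2015), 305--319; arXiv:1407.2339.

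\bibitem{CY} B.-Y. Chen and C.-W. Yang, \emph{On the zero-order Bergman theory}, arXiv:2612.16529.

\bibitem{Chirka} E. M. Chirka, \emph{On extension of the pluripolar singular sets}, Proc. Steklov Inst. Math. \textbf{200} (1993), 369--373.

\bibitem{DP} K. Diederich and P. Pflug, \emph{\"Uber Gebiete mit vollst\"andiger K\"ahlermetrik}, Math. Ann. \textbf{257} (1981), 191--198.

\bibitem{DG} F. Docquier and H. Grauert, \emph{Levisches Problem und Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}, Math. Ann. \textbf{140} (1960), 94--123.

\bibitem{Grauert} H. Grauert, \emph{Charakterisierung der Holomorphiegebiete durch die vollst\"andige K\"ahlersche Metrik}, Math. Ann. \textbf{131} (1956), 38--75.

\bibitem{Gromov} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. \textbf{33} (1991), 263--292.

\bibitem{GZ} Q. Guan and X. Zhou, \emph{A solution of an $L^2$ extension problem with an optimal estimate and applications}, Ann. of Math. \textbf{181} (2015), 1139--1208.

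\bibitem{HP} R. Harvey and J. Polking, \emph{Extending analytic objects}, Comm. Pure Appl. Math. \textbf{28} (1975), 701--727.

\bibitem{Hormander} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem{Joricke} B. J\"oricke, \emph{Hausdorff dimension of Cantor sets and polynomial hulls}, Proc. Amer. Math. Soc. \textbf{134} (2006), 1347--1354.

\bibitem{Josefson} B. Josefson, \emph{On the equivalence between locally polar and globally polar sets for plurisubharmonic functions on $\C^n$}, Ark. Mat. \textbf{16} (1978), 109--115.

\bibitem{Kiselman} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. \textbf{49} (1978), 137--148.

\bibitem{NR} T. Napier and M. Ramachandran, \emph{Structure theorems for complete K\"ahler manifolds and applications to Lefschetz type theorems}, Geom. Funct. Anal. \textbf{5} (1995), 809--851.

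\bibitem{Ohsawa80} T. Ohsawa, \emph{On complete K\"ahler domains with $C^1$-boundary}, Publ. RIMS Kyoto Univ. \textbf{16} (1980), 929--940.

\bibitem{Ohsawa95} T. Ohsawa, \emph{On the extension of $L^2$ holomorphic functions III: negligible weights}, Math. Z. \textbf{219} (1995), 215--225.

\bibitem{OT} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. \textbf{195} (1987), 197--204.

\bibitem{Ransford} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem{SC} A. S. Sadullaev and E. M. Chirka, \emph{On continuation of functions with polar singularities}, Math. USSR-Sb. \textbf{60} (1988), 377--384.

\bibitem{Shiffman} B. Shiffman, \emph{Extension of positive line bundles and meromorphic maps}, Invent. Math. \textbf{15} (1972), 332--347.

\bibitem{Siu} Y.-T. Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. \textbf{27} (1974), 53--156.

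\bibitem{Slodkowski} Z. S\l odkowski, \emph{Analytic set-valued functions and spectra}, Math. Ann. \textbf{256} (1981), 363--386.

\bibitem{Vigny} G. Vigny, \emph{Dirichlet-like space and capacity in complex analysis in several variables}, J. Funct. Anal. \textbf{252} (2007), 247--277.

\bibitem{Wang1} Xieping Wang, \emph{Complete pluripolar sets and removable singularities of plurisubharmonic functions}, arXiv:2210.01416.

\bibitem{Wang2} Xieping Wang, \emph{On the Ohsawa-Takegoshi $L^2$ extension theorem and removable singularities of plurisubharmonic functions}, arXiv:2304.11007.

\bibitem{Yamaguchi} H. Yamaguchi, \emph{Sur une uniformit\'e des surfaces constantes d'une fonction enti\`ere de deux variables complexes}, J. Math. Kyoto Univ. \textbf{13} (1973), 417--433.

\end{thebibliography}

\end{document}
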